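# Zero-cycles of degree one on rationally connected varieties over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assume that Tate–Shafarevich groups are finite. We prove that the Brauer–Manin obstruction is the only obstruction to the existence of a zero-cycle of degree one on every smooth projective rationally connected variety over a number field. Under the same hypothesis, it is then the only obstruction to the Hasse principle for cubic surfaces and quartic del Pezzo surfaces.

## 1. Introduction

Charles and Pirutka [CP] deduce the integral Tate conjecture for cubic fourfolds from the rational one. A main reason to want such integral statements is the local–global conjecture for zero-cycles of Colliot-Thélène–Sansuc and Kato–Saito (see [CT]). Over a global function field, its prime-to-$p$ part follows from an integral Tate conjecture for one-cycles on a model. Over number fields, the counterpart of the rational Tate conjecture for divisors is:

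**(Ш)** *Every abelian variety over a number field has finite Tate–Shafarevich group.*

We show that (Ш) implies the local–global conjecture in degree one for all rationally connected varieties.

**Theorem A.** *Assume* (Ш). *Let $X$ be a smooth projective geometrically rationally connected variety over a number field $k$. Let $(z_v)$ be a family of local zero-cycles of degree one orthogonal to $\operatorname{Br}X$. Then $X$ has a zero-cycle $z$ of degree one. Given a finite set $S$ of places, one can choose $z$ with $\beta(z)=\beta(z_v)$ for all $v\in S$ and $\beta\in\operatorname{Br}X_{k_v}$.*

**Corollary B.** *Assume* (Ш). *Over every number field:*

1. *Smooth Fano complete intersections of dimension at least 3 satisfy the Hasse principle for zero-cycles of degree one.*
2. *A del Pezzo surface of degree 3 or 4 with nonempty Brauer–Manin set has a rational point.*
3. *Smooth cubic hypersurfaces and smooth intersections of two quadrics, of dimension at least 3, satisfy the Hasse principle for rational points.*

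The statements about rational points on cubics also use the recent theorem of Alexeev and Schreieder [AS]: a smooth cubic surface with a zero-cycle of degree one has a rational point.

**Previous results.** Tian and Xu [TX] recently proved the prime-to-$p$ function field analogue of Theorem A, for separably rationally connected varieties with a smooth model. Over number fields the conjecture was known for special classes, notably conic bundles [Sa], fibrations whose fibres satisfy it [HW1], and homogeneous spaces [HW2]. It was open for cubic surfaces, even under (Ш).

Under (Ш), Swinnerton-Dyer [SD] treated certain diagonal cubic surfaces, and [HS, CSS] treat certain Kummer varieties. Wittenberg [Wi] treated intersections of two quadrics (sufficiently general ones in dimension 2), assuming Schinzel's hypothesis as well. Unconditional results include intersections of two quadrics in $\mathbb P^7$ [HB], some families of quartic del Pezzo surfaces over $\mathbb Q$ [CSk], and almost all cubic surfaces over $\mathbb Q$ [BZ].

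**Method.** We reduce to descending a zero-cycle on a variety $V$ through a cyclic extension of prime degree $\ell$. By smoothing combs, as in Kollár [Ko], we construct a locally soluble curve $C:y^\ell=F(t)$ and a zero-cycle on a space $M$ of maps $C\to V$. The main new point is that this cycle can be made *balanced* (§2). This lets us replace $M$, whose geometry is unknown, by a surface with $H^1=0$ (§3). Swinnerton-Dyer's method [SD], with the Selmer group techniques of [MR], then gives a twist for which both $M$ and $C$ have zero-cycles of degree prime to $\ell$ (§4). Evaluation gives such a cycle on $V$. Hypothesis (Ш) is used only in §4.5.

**Conventions.** Fields have characteristic zero and varieties are quasi-projective. "Connected" and "component" are meant geometrically, and connected implies nonempty. The groups $\pi_i$, $H_1$ and $H^i(-,\mathbb Z/n)$ of a variety are those of its complex points. A *fibration* is a smooth morphism of smooth connected varieties with all fibres connected. *Locally soluble* means having a smooth point over every completion.

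Fix a prime $\ell$ and put $G=\mu_\ell$. An *$\ell'$-cycle* is a zero-cycle of degree prime to $\ell$, and an *$\ell'$-extension* is a finite extension of degree prime to $\ell$. On a smooth variety, $\ell'$-cycles can be moved into any dense open set. The twist of a $G$-variety $M$ by $\chi\in k^*/k^{*\ell}$ is $M^\chi$. For $F$ separable of degree divisible by $\ell$, let $\pi:C_F\to\mathbb P^1$ be the cover $y^\ell=F(t)$.

## 2. Balanced cycles

**Lemma 2.1.** *Let $p:E\to B$ be a fibration. Take coefficients $\mathbb Z/n$, and let $I(E/B)$ be the monodromy invariants in $H^1$ of a general fibre. There is an exact sequence*
$$0\to H^1(B)\to H^1(E)\to I(E/B)\to H^2(B)\to H^2(E).$$

*Proof.* Let $O$ be the strict henselization of $B$ at a point of codimension one, with fraction field $K$. The special fibre is integral, so residues give $H^1(E_K)=H^1(E_O)\oplus H^1(K)$. Since $K$ has cohomological dimension one, $H^1(E_O)=H^1(E_{\bar K})^{\operatorname{Gal}}$. Thus, outside a closed set of codimension two, $R^1p_*\mathbb Z/n$ is the direct image of its generic stalk. By purity we may remove that set. Now apply the Leray spectral sequence. ∎

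In particular, if $B$ is simply connected, then $H_1$ of a general fibre surjects onto $H_1(E)$.

A *pair* $(M,M^\flat)$ over $k$ is a morphism $M^\flat\to M$ of smooth connected varieties. Put
$$\Pi=\operatorname{coker}\bigl(H_1(M^\flat)\to H_1(M)\bigr).$$
The geometric cover of $M$ with group $\Pi/n$, together with a section over $M^\flat$, is unique up to unique isomorphism. It therefore descends to a *canonical torsor* $M^{(n)}\to M$ over $k$, functorial in the pair. Evaluating it on a zero-cycle $z$ gives $e_n(z)\in H^1(k,\Pi/n)$.

Call $z$ *$n$-balanced* if $e_n(z)=0$, and *balanced* if this holds for all $n$. Morphisms of pairs preserve both properties.

**Lemma 2.2.** *Let $W\subset M$ be smooth and connected, with $H_1(W)\to\Pi$ onto. There is $n_0$ such that, over any extension of $k$, if $W$ carries an $n_0$-balanced $\ell'$-cycle then it carries a balanced one. One $n_0$ works for all members of a family of finite type, and for all their forms split in degree at most $\ell$.*

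*Proof.* Let $\mathcal A$ be the semi-abelian Albanese variety of $M$ modulo the image of that of $M^\flat$. Let $a:M\to\mathcal A$ be the canonical map vanishing on $M^\flat$. Then $H_1(\mathcal A)=\Pi/\text{tors}$, and $M^{(n)}$ maps to the pullback of $[n]:\mathcal A\to\mathcal A$.

For large $r$, the map $W^{2r}\to\mathcal A$ given by $\sum(a(w_i)-a(w_i'))$ is onto. Its fibres have closed points of bounded degree. So there is $c$, independent of the field, such that every element of $c\mathcal A(k)$ is $a(w)$ for a cycle $w$ of degree zero on $W$. Let $t$ kill the torsion of $\Pi$, and put $n_0=ct$.

Write $e=(e_n)_n$, let $\kappa$ be the Kummer map of $\mathcal A$, and let $\iota:\Pi/\text{tors}\to\Pi$ be multiplication by $t$. Then $e(tw)=\iota\kappa(a(w))$.

A rational point of the torsor $e_{n_0}(z)$ gives $b\in\mathcal A(k)$ with $n_0b=a(z)$. Its inverse image in $e_{n_0n}(z)$ is the torsor of $n$-division points of $b$, because $n_0\Pi$ is torsion-free. Hence $e(z)=\iota\kappa(cb)$. If $a(w)=cb$, then $z-tw$ is balanced.

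Both $c$ and $t$ are bounded in families. For forms, take norms from a splitting field. ∎

**Lemma 2.3.** *Let $O$ be the henselization of $k[s]$ at $s=0$. Let $\mathcal M^\flat\to\mathcal M$ be a morphism of smooth $O$-schemes with connected fibres. Let $P\to\mathcal M$ be a morphism, with $P$ finite étale over $O$. If the special fibre of $P$ is $n$-balanced, so is its generic fibre after adjoining a root of $s$.*

*Proof.* Adjoin a root of $s$ so that the module $\Pi/n$ of the generic pair is unramified. The canonical torsor has zero residue along the special fibre, since it is trivial over the generic fibre of the smooth scheme $\mathcal M^\flat$. So it extends to $\mathcal M$, with its trivialization over $\mathcal M^\flat$. On the special fibre it is therefore a pushout of the canonical torsor. Its value on $P$ vanishes on the special fibre, hence over $O$. ∎

**Lemma 2.4.** *Let $(Y,Y^\flat)\to(B,B^\flat)$ be a morphism of pairs consisting of fibrations, where $B$ and $B^\flat$ have $\pi_1=\pi_2=0$. Let $B'$ be the Galois cover of a dense open subset of $B_{\bar k}$ that trivializes the monodromy on $H^1(-,\mathbb Z/n)$ of the fibres of $Y$. Let $(M,M^\flat)\to(B,B^\flat)$ consist of smooth morphisms, with $M\times_BB'$ connected.*

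*Let $b\in B(k)$, and let $J$ be finite étale over $k$. Suppose $M_b$ carries an $n$-balanced $\ell'$-cycle, and $Y_b$ carries one over each residue field of $J$. Then the pair*
$$\bigl(M\times_BY^J,\ M^\flat\times_{B^\flat}(Y^\flat)^J\bigr)$$
*has one above $b$. Here the powers are fibre powers over $B$ and $B^\flat$.*

*Proof.* Lemma 2.1 gives $H^1(Y)=I(Y/B)$. The monodromy is unchanged by pullback to $M$, so the same lemma gives
$$H^1(M\times_BY^J)=H^1(M)\oplus H^1(Y)^J.$$
Also $H^1(M^\flat)\oplus H^1(Y^\flat)^J$ injects into $H^1$ of the second variety, as one sees by restricting to a general fibre over $M^\flat$. So the canonical torsor of the product is the product of the canonical torsors.

Make the given cycles effective by adding multiples of $n\ell$, and take their product. Each coordinate of its class $e_n$ is a multiple of the class of one factor, hence zero. ∎

## 3. From a balanced cycle to a surface

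Call a smooth projective connected $G$-surface $\Sigma$ *standard* if $H^1(\Sigma,\mathbb F_\ell)=0$, the fixed locus is a smooth connected curve, and there is a rational point outside that curve.

**Proposition 3.1.** *Let $(M,M^\flat)$ be a pair over a number field $k$, with a balanced $\ell'$-cycle. Let $G$ act on $M$, fixing the image of $M^\flat$ pointwise. There is a standard surface $\Sigma$ such that, over every extension of $k$ and for every $\chi$, if $\Sigma^\chi$ has an $\ell'$-cycle then so does $M^\chi$.*

*Proof.* We use the following fact.

(∗) *Let $W$ be smooth, projective and connected, and let $W\to A$ be a morphism to an abelian variety that is onto on $H_1$. For large $j$, the sum map $W^j\to A$ is flat with irreducible fibres.*

Indeed, at a critical point some nonzero invariant 1-form vanishes at all $j$ coordinates. So the critical locus has codimension greater than $j-\dim A$. The fibres are therefore normal of the expected dimension, and the Stein factorization is étale, hence trivial. The same argument applies to a connected finite étale cover of $W^j$, mapping to an isogeny cover of $A$ surjectively on $H_1$. Moreover every fibre meets $(W^\circ)^j$, for any dense open $W^\circ\subset W$.

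**Step 1: a balanced rational point.** After compactifying equivariantly and multiplying by $\mathbb P^2$ with a nontrivial linear action, we may assume that $M$ is projective, $\dim M\ge2$, and $G$ acts nontrivially. Put $\Lambda=H_1(M)$ and $A=\operatorname{Alb}M$.

Take a multiple of the balanced cycle and add a large multiple of a closed point of $M^\flat$. Move the result on an ample curve through its support. This gives a reduced effective balanced cycle $z$ of large degree $j=1+\ell j'$, at which the sum map to $A$ is smooth.

Let $X_0\subset\operatorname{Hilb}^jM$ be the open set of subschemes with at least $j-1$ distinct points at which the sum map is smooth. It is smooth. Its fundamental group is the quotient of $\pi_1(M)\wr S_j$ by the normal closure of a transposition, which is $\Lambda$. Let $X_0^\flat\subset M^\flat\times M^{j'}$ be the open set where $r+\sum_iG\cdot m_i$ is reduced and lies in $X_0$.

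The group $\Pi$ of $(X_0,X_0^\flat)$ is a quotient of that of $(M,M^\flat)$. Sum the torsor $M^{(n)}$ over the points of a cycle and push it out to this quotient. On $M^\flat\times M^{j'}$ the result is geometrically trivial. It is trivial on $(M^\flat)^{1+j'}$, hence trivial. So it is the canonical torsor of $X_0$, and $z\in X_0(k)$ is balanced.

**Step 2: removing torsion.** Let $\Lambda^\flat\subset\Lambda$ be the image of $H_1(X_0^\flat)$. Let $t$ kill the torsion in $\Lambda$ and in $\Lambda/\Lambda^\flat$. Choose $x_1\in X_0^{(t)}(k)$ above $z$ that lifts to every $X_0^{(tn)}(k)$. Let $(X,x)\to(X_0^{(t)},x_1)$ be the pointed cover with fundamental group $t\Lambda$.

The inverse image $X^\flat$ of the section $X_0^\flat\to X_0^{(t)}$ is connected. Each element of $G$ has a unique lift to $X$ fixing the image of $X^\flat$. So $G$ acts on $X$ over $k$.

Dividing the sum map by $t$ gives $\alpha:X\to A$ with $\alpha(x)=0$. It is an isomorphism on $\pi_1$. It is a fibration by (∗), since the nonreduced subschemes meet each fibre in smaller dimension. As $A$ is aspherical, $H^2(A)\to H^2(X)$ is injective. Lemma 2.1 gives $I(X/A)=0$.

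The image $\Lambda^\flat\cap t\Lambda$ of $H_1(X^\flat)$ is saturated in $t\Lambda$. So it equals $H_1(A^\flat)$ for an abelian subvariety $A^\flat$, and $\alpha(X^\flat)$ lies in a coset of $A^\flat$. By the choice of $x_1$, this coset is an infinitely divisible point of $(A/A^\flat)(k)$. It is zero by the Mordell–Weil theorem. In particular, the action induced by $G$ on $A$ fixes $0$.

**Step 3: removing the Albanese variety.** Take a large prime $p\ne\ell$, and put
$$X'=\Bigl\{(x_i)\in X^p:\sum\alpha(x_i)=0\Bigr\}.$$
This is a fibration over $A'=\ker(A^p\to A)$ with $I(X'/A')=0$. Hence $H^1(X',\mathbb F_\ell)=H^1(A',\mathbb F_\ell)$, which has no invariants under the cyclic permutations $\mathbb Z/p$.

Remove the diagonal, divide by $\mathbb Z/p$, and take a smooth projective $G$-compactification $X''$. Then $H^1(X'',\mathbb F_\ell)=0$. The point $(x,\dots,x)$ gives a rational point of $X''$ by the Lang–Nishimura lemma. By (∗), the locus $\sum\alpha=0$ in $(X^\flat)^p$ is geometrically irreducible. So the fixed locus of $X''$ has a component defined over $k$. Since $\ell\nmid jp$, an $\ell'$-cycle on $X''^\chi$ gives one on $M^\chi$.

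**Step 4: cutting down.** Multiply $X''$ by the projective space of three copies of the regular representation. Every fixed component now has codimension at least 3, and the identity character occurs at least three times in its normal bundle.

Blow up a fixed component defined over $k$, giving weight $i$ to the normal directions of character $i$, for $0<i<\ell$. Outside a closed set of codimension at least 3, the result is smooth, has $H^1(-,\mathbb F_\ell)=0$, and has the exceptional divisor as its fixed locus.

In the quotient by $G$, take a general complete intersection surface of large degree through the image of a non-fixed rational point. Its inverse image $\Sigma$ is standard, by Bertini's theorem and the quasi-projective Lefschetz theorem [GM, II.1.2]. ∎

## 4. Simultaneous twists

**Theorem 4.1.** *Assume* (Ш). *Let $\Sigma$ be a standard surface over a number field $k$. Let $F\in k[t]$ have degree $d\ge10$ divisible by $\ell$, and Galois group $S_d$ over $k(\mu_\ell)$. Suppose $C_F$ is locally soluble. Suppose also:*

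- *if $\ell$ is odd, that $d$ is odd and $[k(\mu_\ell):k]=2$;*
- *if $\ell=2$, that modulo some odd prime $F$ has degree $d$, one double root, and no other multiple root.*

*Then over some $\ell'$-extension there is $\chi$ such that $\Sigma^\chi$ and $C_F^\chi$ both have zero-cycles of degree one.*

### 4.1 Prym varieties

Let $\pi:C\to D$ be a ramified $G$-cover of curves, with the same tangent character at all ramification points. Let $B\subset D$ be the branch set, so that $\ell$ divides $|B|$, and fix $o\in D(k)$. Put
$$U=J(D)[\ell],\qquad \tilde H=\mathbb F_\ell^B/\langle(1,\dots,1)\rangle,\qquad H=\ker(\text{sum}:\tilde H\to\mathbb F_\ell).$$

Let $\tilde W$ be the group of $G$-invariant geometric divisor classes on $C$ with norm in $\mathbb Zo$, modulo $\pi^*o$. Invariant classes are sums of pullbacks and ramification points, so there is an exact sequence
$$0\to U\to\tilde W\to\tilde H\to0.$$
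Let $W$ and $W^1$ be the subsets of degree $0$ and $1$ modulo $\ell$. Let $c\in H^1(k,W)$ be the class of the torsor $W^1$, and $\bar c$ its image in $H^1(k,H)$. None of these objects changes when $C$ is twisted.

Let $A=\ker(J(C)\to J(D))$, with its polarization $\phi:A\to\hat A$ of kernel $U$. Let $\omega$ be the cyclotomic character modulo $\ell$. Put $\lambda=\zeta_\ell-\zeta_\ell^{-1}$ for odd $\ell$, and $\lambda=2$ for $\ell=2$. Then $W=A[\lambda]$, and $\lambda$ factors over $k$ as
$$A\xrightarrow{\phi}\hat A\xrightarrow{\psi}A^\omega,\qquad\ker\psi=H.$$

For each $\chi$, these isogenies of $A^\chi$ and their $\omega$-twists define local conditions $L_v(X)$ and Selmer groups $\operatorname{Sel}(X)$ for $X=U,H,U\omega,H\omega$. Write $s(X)=\dim\operatorname{Sel}(X)$. The conditions for $U$ and for $U\omega$ are self-dual. Those for $H$ and $H\omega$ are dual to each other.

We apply this to $C_2=C_F\to\mathbb P^1$, where $U=0$, and to a curve $C_1\subset\Sigma$ chosen next. From now on $U$ refers to $C_1$, and $d_i=|B_i|$.

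### 4.2 Choice of $C_1$

Let $o\in\Sigma/G$ be the image of the given rational point, and $\Delta\subset\Sigma/G$ the branch curve. Choose a sufficiently ample $\mathcal L$ on $\Sigma/G$. Require $\mathcal L$ to be a square if $\ell$ is odd, and $\mathcal L\otimes K_{\Sigma/G}$ to be a square if $\ell=2$. Consider the curves $D\in|\mathcal L|$ through $o$, and their inverse images $C_1$. Then $d_1$ is even. For $\ell=2$, a rational theta characteristic gives an invariant quadratic form $q$ on $U$.

**The geometric monodromy on $\tilde W_1$ is**
$$\operatorname{Hom}(\tilde H_1,U)\rtimes(\Gamma_U\times S_{d_1}),$$
**where $\Gamma_U=\operatorname{Sp}(U)$ for odd $\ell$ and $\Gamma_U=O(q)$ for $\ell=2$.**

Since $H^1(\Sigma/G,\mathbb F_\ell)=0$, the vanishing cycles span $U$. They are conjugate up to sign. So the image on $U$ is irreducible and generated by transvections. By [Mc] it is $\Gamma_U$ or, when $\ell=2$, a symmetric group. A member with an $E_6$ singularity excludes the latter, since transpositions cannot realize the $E_6$ diagram.

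The image on $B_1$ is $S_{d_1}$, because $\Delta$ is irreducible. Nodal members act trivially on $B_1$, and members tangent to $\Delta$ act trivially on $U$. So we obtain the product.

The unipotent part is $U\otimes N$ for a submodule $N\subset\tilde H_1^\vee$. If $N$ is proper, it consists of constant vectors, and the unipotent part acts trivially on $W_1$. We have $H^1(\Gamma_U,U)=0$: use $-1$ for odd $\ell$, and [JP] for $\ell=2$ and large genus. So $W_1\to H_1$ would split equivariantly. Then, for general $b_1,b_2\in\Delta$, the class $b_1-b_2$ would be divisible by $\ell$ on the generic member through $o,b_1,b_2$.

This is impossible. In that subsystem the reducible members have codimension at least two, as the vanishing cycles are nonzero. So the Picard group of its generic member is that of the blow-up at the three points. There, a difference of two exceptional curves is not divisible by $\ell$. This proves the claim.

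By Hilbert irreducibility, choose $D$ so that the Galois group $\Gamma$ of $E=k(\tilde W_1,\tilde W_2)$ is as large as possible. It is the product of $S_{d_2}$ with the group above, where for odd $\ell$ we enlarge $\Gamma_U$ to the similitudes of multiplier $\omega=\pm1$.

By weak approximation we can also arrange the following at large primes of good reduction for $C_2$. In each case $D$ meets the relevant discriminant transversally, so inertia acts through the geometric local monodromy.

- At $\mathfrak p_1$, the curve $D$ becomes simply tangent to $\Delta$. For odd $\ell$, take $\mathfrak p_1$ inert in $k(\mu_\ell)$.
- For $\ell=2$, at $\mathfrak p_2$ the curve $D$ acquires one node.

Finally make an $\ell'$-extension, linearly disjoint from $E$, with prescribed completions.

- For odd $\ell$, take an unramified place over $\mathfrak p_1$ whose degree is the odd part of $|\Gamma|$. Its decomposition group in $\Gamma$ is then a 2-group.
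- For $\ell=2$, keep places of degree one over $\mathfrak p_1$ and $\mathfrak p_2$. Take a place $\mathfrak p_0$ over the prime in the hypothesis that splits completely in $E$, and at which $J(C_2)$ has split toric rank one and component group of even order.

### 4.3 Changing the twist

Call $\chi$ *admissible* if, for both curves and all $v$, the curve $C^\chi$ has a $k_v$-divisor of degree one and $c$ dies in $H^1(k_v,A^\chi)$. The trivial twist is admissible. The condition at $v$ is automatic in two cases: when the twisted covers have good reduction, and when, for both curves, the decomposition group fixes a point of $W^1$ and has an orbit of length prime to $\ell$ on $B$. All Frobenius elements used below have the second property.

**(a) Local conditions.** Let $\chi$ ramify at a good prime $v\nmid\ell$ with Frobenius $g$. The inertia invariants in $A^\chi[\ell^\infty]$ are $W$. Those in $\hat A^\chi[\ell^\infty]$ are the linear dual $W^\vee$, an extension of $U\omega$ by $H$. Writing $X_g$ for coinvariants, we get
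$$L_v(U)\cap H^1_{\rm ur}=\ker(U_g\to W_g),\qquad L_v(H)\cap H^1_{\rm ur}=\ker(H_g\to W^\vee_g),\tag{1}$$
and likewise after twisting by $\omega$.

Put $\tau=s(H)-s(H\omega)$. By the Greenberg–Wiles formula, introducing ramification at $v$ changes $\tau$ by
$$\dim(W\omega)^g-\dim W^g.\tag{2}$$
If $g$ has a cycle of length prime to $\ell$ on $B$, then $\mathbb F_\ell^B\cong H\oplus\mathbb F_\ell^2$ as a $g$-module. So $\dim H^g$ is the number of cycles minus two.

For $\ell=2$, unramified twisting at $\mathfrak p_1$ or $\mathfrak p_2$ changes no local condition. Indeed, inertia acts on $T_2A_1$ and $T_2\hat A_1$ by a transvection that is nontrivial modulo 2. The component groups therefore have odd order, and the conditions for $U,H_1,W_1$ are the unramified ones. Such twisting also preserves admissibility, since the reductions of the curves are geometrically irreducible.

**(b) Existence of twists.** *Given an admissible $\chi$, we can introduce ramification at new good primes $v_i$ without changing any other local condition, or admissibility at any other place. For $\ell=2$ we require that the product of their Frobenius elements be even on $B_2$.*

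Let $S$ contain the archimedean places, the places over $\ell$, the bad places and those ramified in $\chi$. Let $k_S$ be the maximal abelian extension of exponent $\ell$ unramified outside $S$. Consider the idèle with uniformizers at the $v_i$.

For odd $\ell$ we have $E\cap k_S=k$. For $\ell=2$, this field is cut out by the two sign characters and the Dickson character of $O(q)$. Inserting suitable units at $\mathfrak p_1$ and $\mathfrak p_2$ makes the Artin symbol of the idèle trivial on it.

By Chebotarev's theorem, one more prime $v'$ cancels the symbol in $k_S$. We can take its Frobenius trivial on $\mu_\ell$, without fixed vectors on $U$, and of cycle type $(1,d_i-1)$ on $B_i$. All our modules then have zero local cohomology at $v'$. Class field theory gives the required element of $k^*$.

The same argument lets us multiply $\chi$ by a uniformizer at $\mathfrak p_1$ for odd $\ell$, or by a nonsquare unit at $\mathfrak p_0$ for $\ell=2$. Both operations preserve admissibility.

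**(c) Shrinking.** Suppose the new conditions for $X$ and its dual meet the unramified ones trivially at the $v_i$. Suppose also that both Selmer groups surject onto the unramified cohomology there. By Poitou–Tate duality, relaxing the conditions at the $v_i$ adds no classes. So the new Selmer groups are the kernels of localization.

To find such primes, note that
$$H^1(\Gamma,H_i)=\langle\bar c_i\rangle\ne0,$$
while $H^1(\Gamma,X)=0$ for our other modules. Indeed, the unipotent part of $\Gamma$ has no quotient isomorphic to any of them, and $H^1(\Gamma_U,U)=0$. Also $H^0$ and $H^1$ of $S_{d_i}$ with values in $\tilde H_i$ vanish, by Shapiro's lemma and Nakaoka's stability theorem.

Each of our modules $X$ is simple. So a class outside $H^1(\Gamma,X)$ maps $\operatorname{Gal}(\bar k/E)$ onto $X$. By Chebotarev's theorem, it is nonzero at infinitely many primes with any prescribed Frobenius $g\in\Gamma$ such that $X_g\ne0$. For odd $\ell$ we can do this for two classes at once, since $2/\ell<1$.

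### 4.4 Minimal Selmer groups

We now reach an admissible twist with
$$s(U)=0,\quad s(H_i)=1,\quad\text{and, for odd }\ell,\quad s(U\omega)=s(H_i\omega)=0.\tag{3}$$
Unless stated otherwise, $g$ is block diagonal on $\tilde W_1$, has no eigenvalue $1$ or $\omega(g)$ on $U$, and has type $(1,d_i-1)$ on $B_i$. Such elements exist for each value of $\omega(g)$.

**The case $\ell=2$.** The parity of $s(H_2)$ changes under twisting by the sum of the local norm indices [Mo, Theorem 10.12]. For the unramified quadratic twist at $\mathfrak p_0$, the norm cokernel has dimension one. So we can make $s(H_2)$ odd.

Use (c), with $\dim U^g=1$, to kill $\operatorname{Sel}(U)$. Use type $(1,1,d_1-2)$ on $B_1$ to reduce $s(H_1)$ to one. Use pairs of primes of type $(1,1,d_2-2)$ on $B_2$ to reduce $s(H_2)$ to one.

**The case of odd $\ell$.** First we make
$$\nu=\tau_1+s(U)+s(U\omega)$$
odd. If it is even, introduce ramification at $\mathfrak p_1$. The original inertia group $I$ there acts on $T_\ell A_1$ by a pseudo-reflection over $\mathbb Z_\ell[\zeta_\ell]$, with eigenvalue $-1$ modulo $\lambda$. The corresponding summand has no local cohomology. So (1) and (2) hold with $W_1$ replaced by $W_1^I=U\oplus H_1^I$, on which $g$ is semisimple.

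By [MR, Theorem 1.4], the parities of $s(U)$ and $s(U\omega)$ change by $\dim U^g$ and $\dim U^{-g}$. So, modulo 2, $\nu$ changes by
$$\dim(H_1^I)^g+\dim(H_1^I)^{-g}\equiv\dim H_1^I=d_1-3,$$
because $g$ is orthogonal on $H_1^I$. This is odd.

Next take $\omega(g)=-1$. Let $g$ have simple eigenvalues $1$ and $-1$ on $U$, and be a transposition on $B_1$. Choose its off-diagonal part so that $g$ fixes a point of $W_1^1$ and exactly one of the connecting maps
$$H_1^g\to U_g,\qquad(H_1\omega)^g\to(U\omega)_g$$
is nonzero. By (1) and (c), we can lower either of $s(U)$, $s(U\omega)$ by one while keeping the other. By (2), $\tau_1$ changes by an odd number. We thus reach $s(U)=s(U\omega)=0$ with $\tau_1$ odd.

Return to the default action on $U$. For $\omega(g)=-1$, formula (2) equals two minus the number of odd cycles. Types $(2,d_1-2)$ and $(1,1,1,d_1-3)$ let us reach $\tau_1=1$. Types $(1,d_2-1)$ and $(1,1,d_2-2)$ then let us reach $\tau_2=1$ without affecting $C_1$.

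Finally, if $s(H_i\omega)>0$ then $s(H_i)\ge2$. By (c), a prime with $\omega(g)=1$ and type $(1,1,d_i-2)$ lowers both by one. Repeating gives (3).

### 4.5 End of the proof

Let $A$ be either twisted Prym variety, and put $T=\text{Ш}(A)[\ell^\infty]$. It is finite by (Ш). By (3), $\phi$ is injective on $T$. So the Cassels–Tate pairing $(x,y)=\langle x,\phi y\rangle$ is perfect and antisymmetric.

For odd $\ell$, (3) gives $|T[\lambda^2]|\le\ell$. So $T$ is a cyclic module over $\mathbb Z_\ell[\zeta_\ell+\zeta_\ell^{-1}]$, whose elements are self-adjoint. Then $(ax,x)=(x,ax)=-(ax,x)$, and hence $T=0$.

For $\ell=2$, the group $T$ is cyclic, so it has order at most two. The self-pairing of the image of $c$ equals that of $[\operatorname{Pic}^1]$ in $\text{Ш}(J(C^\chi))$. Let $\gamma$ be the genus. By [PS], $\langle x,x\rangle=\langle x,[\operatorname{Pic}^{\gamma-1}]\rangle$ for all $x$, and $[\operatorname{Pic}^{\gamma-1}]$ has zero self-pairing when there are local divisors of degree one everywhere. Since $2[\operatorname{Pic}^1]=0$, the self-pairing of $[\operatorname{Pic}^1]$ vanishes for either parity of $\gamma$. So $c$ has trivial image in $T$.

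In both cases, $C_1^\chi$ and $C_2^\chi$ have rational divisor classes of degree one. The obstruction in $\operatorname{Br}k$ to representing such a class by a divisor is locally trivial, hence zero. ∎

## 5. Three auxiliary lemmas

The first is a variant of results of Kollár and Szabó.

**Lemma 5.1.** *Let $V/k$ be smooth, projective and rationally connected, of dimension at least 3. The scheme $\mathcal P$ of very free maps $\mathbb P^1\to V$ has an open subvariety $R$ on which $r\mapsto(r(0),r(\infty))$ is a fibration over $V^2$.*

*Proof.* Consider maps $f$ from trees of rational curves with $i\le2$ marked points $p_j$, such that $H^1(f^*T_V(-\sum p_j))=0$. They form a stack smooth over $V^i$, and maps with irreducible source are dense in each fibre. So such a tree with a very free component determines a component of a fibre of $\mathcal P\to V^i$, its *smoothing*. The smoothing is invariant under deformation within the fibre. The smoothings of a family that is smooth over $V^i$ fill out an open set (EGA IV, 15.6.5).

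By [KS, Theorem 16], there is a geometrically irreducible family of very free curves through any two rational points. Applied at the generic point of $V^2$, this gives an open $R_1\subset\mathcal P$ that is a fibration over a dense open subset of $V^2$.

Choose a finite Galois-stable set of components $W_i$ of $\mathcal P$ whose curves cover $V$. Join a variable point $b\in V$ to one curve of each $W_i$ by curves of $R_1$. These trees form an irreducible family, with irreducible general fibre over $b$. Their smoothing is a component $W$ of $\mathcal P$ defined over $k$. Evaluation $W\to V$ at $0$ is onto, with connected general fibre.

Let $a\in V$, and let $\sigma$ be a component of $W_a$. Attach a curve of $W$ to a curve of $\sigma$ at a point other than $0$. These trees form an irreducible family. It specializes to the union at $a$ of a curve of $\sigma$ and a curve of any other component of $W_a$. So its smoothing is independent of $\sigma$. This gives an open $R_2\subset\mathcal P$ that is a fibration over $V$.

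Chains of three curves from $R_2,R_1,R_2$, the last one reversed, form a fibration over $V^2$. Let $R$ be the union of their smoothings. ∎

**Lemma 5.2.** *Let $Q$ be a smooth connected curve over a number field $k$. Let $\mathcal C\to Q$ be smooth, and suppose each fibre has a component defined over its ground field. Let $q_1$ be a closed point of degree prime to $\ell$ with locally soluble fibre. Then there are infinitely many such points $q$.*

*Let $q_2$ be another closed point with locally soluble fibre, and fix finitely many finite places of $k(q_2)$. We can require that $k(q)$ have places with the same completions, at which $q$ is arbitrarily close to $q_2$.*

*Proof.* Let $\partial$ be the boundary of $Q$. Take $\mathfrak d=Nq_1+q_2$ of large degree prime to $\ell$, omitting $q_2$ if none is given. Put
$$h=\sum h_i^2+\epsilon h'.$$
Here $(h_i)$ is a basis of $H^0(N'q_1-\partial)$ with $N>2N'\gg0$, the function $h'\in H^0(\mathfrak d-2\partial)$ is general, and $\epsilon\in\mathbb Q$ is small. Then $h$ has polar divisor $\mathfrak d$ and vanishes on $\partial$. It is nonnegative at all real points outside small neighbourhoods of $q_1$ and $q_2$.

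Let $q=\{h=-1/a\}$, where $a$ is a highly divisible positive integer. By Hilbert irreducibility we may assume that $q$ is a closed point. Outside a finite set $S$ independent of $a$, it does not meet $\partial$, so its fibre is soluble by Lang–Weil and Hensel. At the finite places of $S$ and at the real places, $q$ is close to $q_1$ or $q_2$, so its fibre is again soluble. The last assertion follows from Krasner's lemma, as $q_2$ is a simple pole. ∎

For a cyclic extension $L/K$ of number fields of degree $\ell$, let $\mathfrak o\subset L$ be the ring of elements integral at all non-split finite places. Its integral closure in any finite extension is principal, because primes of degree one generate class groups.

**Lemma 5.3.** *Let $V^\circ$ be dense and open in a smooth projective connected variety $V$ over a number field $k_0$. Take models over $\mathcal O_{k_0,S}$ with $S$ large. Let $K\supset k_0$, and let $L/K$ be cyclic of degree $\ell$ and split above $S$. If $V_L$ has an $\ell'$-cycle, then $V^\circ(\mathfrak o)\ne\emptyset$ after an $\ell'$-extension of $K$.*

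*Proof.* We first show that an open $\Omega\subset\mathbb A^m_{\mathfrak o}$ with a point over every residue field has an $\mathfrak o$-point. Take an integral point that lies in $\Omega$ at almost all primes, and another that lies in $\Omega$ at the remaining ones. The line through them reduces us to $m=1$.

Let $P\in\mathcal O_L[t]$ be nonzero and vanish on the complement of $\Omega$. Choose $\theta\in\mathcal O_L$ lying in $\Omega$ at the ramified primes and at the non-split primes of small norm, with $P(t+\theta)$ coprime to a Galois conjugate. For $t\in\mathcal O_K$, an inert prime dividing $P(t+\theta)$ divides the resultant of these two polynomials. So only finitely many primes need attention, and a congruence on $t$ deals with each.

By Sylow's theorem, every $\ell'$-extension of $L$ embeds in $LK'$ for an $\ell'$-extension $K'/K$. So we may assume there is $x\in V(L)=V(\mathfrak o)$. Embed $V$ by an $\ell$-th power of a very ample bundle. Consider the $(\dim V)$-tuples of linear forms vanishing at $x$ that cut out an étale scheme whose other points lie in $V^\circ$.

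By Bertini's theorem, for $S$ large independently of $x$, this open condition has a solution over every residue field. So it has one over $\mathfrak o$. The residual scheme has degree $-1$ modulo $\ell$, and so has a point of degree prime to $\ell$. Enlarge $K$ once more. ∎

## 6. Descent through a cyclic extension

Put $k_0=\mathbb Q(\mu_\ell)\cap\mathbb R$.

**Proposition 6.1.** *Assume* (Ш). *Let $V/k_0$ be smooth, projective and rationally connected, of dimension at least 3. Suppose there is a torsor $\mathcal T\to V$ under a quasi-trivial torus with $\pi_1(\mathcal T)=\pi_2(\mathcal T)=0$. Then there is a finite set $S$ of places with the following property.*

*Let $L_0/K_0$ be a cyclic extension of degree $\ell$ of totally real fields containing $k_0$, split above $S$. If $V_{L_0}$ has an $\ell'$-cycle, so does $V_{K_0}$.*

### 6.1 The space of teeth

Take $R$ from Lemma 5.1. For a $G$-torsor $Z$, write $V^Z$ for the variety of maps $Z\to V$. Let $Y_Z$ consist of the triples $(r',r,\tilde x)\in R\times R^Z\times\mathcal T^Z$ such that, for all $g\in Z$,
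$$r_g(0)=r'(0)\quad\text{and}\quad\tilde x_g\text{ lies over }r_g(\infty).$$
Let $Y^\flat$ consist of the triples independent of $g$. Then $(Y_Z,Y^\flat)\to(\mathcal T^Z,\mathcal T)$ consists of fibrations. It is a twist of the case $Z=G$.

Choose a dense open subset of $V^2$ over which $R$ is a topological fibre bundle, and let $V^\circ$ be its second projection. *If $\tilde x$ lies over $(V^\circ)^Z$, then $H_1(Y_{Z,\tilde x})\to H_1(Y_Z)$ is onto.*

To see this, apply Lemma 2.1 to $z=r'(0):Y_Z\to V$. It shows that $H_1(Y_Z)$ is generated by $H_1$ of $R_z\times(R_z\times_V\mathcal T)^Z$ for general $z$. Applied to $R_z\times_V\mathcal T\to\mathcal T$, it shows that $H_1$ of the $g$-th factor is generated by its fibre over $\tilde x_g$.

Let $n_0$ be given by Lemma 2.2 for all these fibres. Spread everything out over $\mathcal O_{k_0,S}$, with $\ell$ invertible and Lemma 5.3 valid. By Lang–Weil, for $S$ large, the fibres of $Y^\flat$ over $V^\circ$, and those of all twists of $Y_G^{(n_0)}$ over $(V^\circ)^Z$, have points over finite residue fields. This fixes $S$.

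Now let $L_0/K_0$ be as in the proposition. Pass to an $\ell'$-extension $K\supset K_0(\mu_\ell)$ over which Lemma 5.3 gives a point of $V^\circ(\mathfrak o)$. Write $L=KL_0$ and $Z=\operatorname{Spec}L=\{y^\ell=a\}$. The point lifts to $\tilde x\in\mathcal T(\mathfrak o)$, since the relevant class groups vanish. View $\tilde x$ in $\mathcal T^Z(K)$, and let $\Theta$ be the fibre of $Y_Z^{(n_0)}$ over it. It is smooth and connected.

*The variety $\Theta$ has a point at every place $v$ not split in $L$.* At an inert place this follows from Lang–Weil and Hensel. At a ramified place, a point of $\Theta(K_v)$ is an equivariant lift to $Y_G^{(n_0)}$ of the map $Z_{K_v}\to\mathcal T^G$ defined by $\tilde x$. That map is integral and reduces to a point of the diagonal $\mathcal T$. Above this point, $Y^\flat$ has a rational point, whose canonical lift is fixed by $G$. Equivariant Hensel lifting applies because $v\nmid\ell$.

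### 6.2 Spaces of maps

For $N\ge0$, consider maps $\rho:\mathbb P^1\to V$ such that all summands of $\rho^*T_V$ have degree at least $(\ell-1)N$. Let $M_N^\flat$ be the component containing the maps $r\circ\varphi$, where $r\in R$ and $\varphi:\mathbb P^1\to\mathbb P^1$ has degree $(\ell+1)N$. It is defined over $k_0$.

For $F$ of degree $\ell N$, consider maps $f:C_F\to V$ with
$$H^1(f^*T_V\otimes\pi^*\mathcal O(-1))=0.$$
They include the maps $\rho\circ\pi$ with $\rho\in M_N^\flat$, since $\pi_*\mathcal O=\bigoplus_{i<\ell}\mathcal O(-iN)$. Let $M_F$ be the component containing these maps. Then $(M_F,M_N^\flat)$ is a pair, and $G$ acts on $M_F$ fixing $M_N^\flat$.

We fix the numerical data before constructing any curve. Let $\delta$ be the degree of a finite étale map from a dense open subset of $\Theta$ onto an open subset of affine space. After an $\ell'$-extension, $\Theta$ has a closed point of $\ell$-power degree. Let $J_1$ be five copies of it, and put
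$$N_0=\deg J_1+2\delta,\qquad d=\ell N_0.$$
Then $d\ge10$, and $d$ is odd if $\ell$ is odd. Let $\mathcal H$ be a dense open set of polynomials of degree $d$, defined over $k_0$, on which the $M_F$ form a topologically locally trivial family. Let $n$ be given by Lemma 2.2 for this family, with $W=M_F$.

Suppose the fibre of $C_F$ over $0$ is identified with $Z$. Put
$$\hat M_F=M_F\times_{V^Z}\mathcal T^Z,\qquad\hat M_N^\flat=M_N^\flat\times_V\mathcal T.$$
Let $B'$ be the cover attached to $Y_Z\to\mathcal T^Z$ in Lemma 2.4. Call $F$ *good* if the pair $(\hat M_F,\hat M_N^\flat)$ has an $n$-balanced $\ell'$-cycle above $\tilde x$, and $\hat M_F\times_{\mathcal T^Z}B'$ is connected. The constant polynomial $F=a$ is good, since then $\hat M_F=\mathcal T^Z$.

### 6.3 Adding teeth

**Lemma 6.2.** *Let $F$ be good of degree $\ell N$ over $K$, and let $J$ be a finite étale $K$-scheme with a map to $\Theta$. There is a flat family of curves over a smooth connected curve $Q$, with a point $q_0\in Q(K)$, such that:*

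1. *the fibre at each closed point $q\ne q_0$ is $C_{F_q}$, with $F_q$ good of degree $\ell(N+\deg J)$ and in a prescribed dense open set;*
2. *the fibre at $q_0$ is nodal, contains $C_F$, and has a smooth point over each residue field of $J$.*

*Proof.* Embed $J$ in $\mathbb G_m$, with coordinates $\tau_j$. Put
$$F_s(t)=F(t)\prod_j\bigl((t-s\tau_j)^\ell-s^{3\ell}\bigr)+s^mF'(t),$$
where $m$ is large and $F'$ is general of degree $\ell(N+\deg J)$. Work over the ring $O$ of Lemma 2.3.

Blow up $\mathbb P^1_O$ to a model $\mathcal D$ whose special fibre has components with coordinates
$$t,\qquad t/s,\qquad u_j=(t-s\tau_j)/s^2,\qquad w_j=(t-s\tau_j)/s^3.$$
Let $\mathcal C$ be its normalization in $y^\ell=F_s$. The vertical multiplicities of $F_s$ are divisible by $\ell$, so the cover is étale at the nodes. Above the four kinds of components we find, respectively,
$$C_F,\qquad Z\times\mathbb P^1,\qquad Z\times\mathbb P^1,\qquad y^\ell=a(w_j^\ell-1).$$
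The points $w_j=1$ give (2). The fibre over the section $t=0$ is $Z_O$.

A point $(f,(r_j',r_j)_j,\tilde x')$ of $\hat M_F\times_{\mathcal T^Z}Y_Z^J$ defines a map from the special fibre of $\mathcal C$ to $V$. On the four kinds of components it is, respectively,
$$f,\qquad\text{the constant maps }f|_Z,\qquad r_{j,g}(u_j),\qquad r_j'(w_j^{-\ell}).$$

The pullback of $T_V$, twisted by $-Z$, has $H^1=0$. Indeed, $H^1$ vanishes on the first and third kinds after twisting down by their nodes. It vanishes on the second and fourth kinds without that twist. So the relative space of maps is smooth over $V^Z_O$ at these points. The corresponding $\flat$-product defines maps from the special fibre of $\mathcal D$.

Let $\mathcal M$ and $\mathcal M^\flat$ be the irreducible components containing these two families, in the loci of maps from $\mathcal C$ and $\mathcal D$ where this $H^1$ vanishes. Remove the other components of their special fibres. Their special fibres are then connected, and so are their generic fibres, by smoothness.

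Consider a configuration built from a single $r\in R$, with $f=r\circ\varphi\circ\pi$. It factors through $r$ by a map of degree $(\ell+1)(N+\deg J)$ from the special fibre of $\mathcal D$ to $\mathbb P^1$. That map deforms to $\mathcal D$. Hence the two generic fibres are $M_{F_s}$ and $M^\flat_{N+\deg J}$.

By Lemma 2.2, $Y_{Z,\tilde x}$ carries a balanced $\ell'$-cycle over each residue field of $J$. Lemma 2.4 gives an $n$-balanced $\ell'$-cycle above $\tilde x$ on the special fibre of $\mathcal M\times_{V^Z}\mathcal T^Z$. Lift it above $\tilde x$ by smoothness, and apply Lemma 2.3. The pullback of $B'$ is connected on the special fibre, hence on the generic fibre.

Thus $F_s$ is good after adjoining a root of $s$. Spreading out gives $Q$. ∎

### 6.4 Proof of Proposition 6.1

Apply Lemma 6.2 to $F=a$ and $J_1$, and specialize at a closed point of degree prime to $\ell$. After enlarging $K$, we have a good $F$ with $C_F$ connected.

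Let $S_1$ be the finite set of places where $C_F$ has no point. These places are not split in $L$, because $C_F$ contains $Z$. So $\Theta$ has points at them. By weak approximation on affine space, $\Theta$ has an étale subscheme of degree $\delta$ with a $K_v$-point for every $v\in S_1$. Let $J_2$ be two copies of it.

Apply Lemma 6.2 to $F$ and $J_2$. The special fibre is now locally soluble and has the component $C_F$. Apply Lemma 5.2 to the smooth locus of the family. We obtain $F_1\in\mathcal H$ over an $\ell'$-extension of $K_0$, such that $C_{F_1}$ is locally soluble and $M_{F_1}$ has an effective $n$-balanced cycle of some degree $j$ prime to $\ell$.

It remains to meet the other hypotheses of Theorem 4.1. Let $\mathcal Q/K_0$ parametrize triples consisting of $F\in\mathcal H$, a reduced cycle $P$ of degree $j$ on $M_F\times\mathbb A^1$, and a point of the torsor $e_n(P)$. This variety is smooth and connected. Using the $\mathbb A^1$-coordinates to generate the field of definition, we get from $F_1$ a closed point $q_1\in\mathcal Q$ of degree prime to $\ell$ whose curve is locally soluble.

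Choose a finite extension $K_1/K_0$ with $M^\flat_{N_0}(K_1)\ne\emptyset$, linearly disjoint from $K_0(\mu_\ell)$. Choose $F_2\in\mathcal H(K_1)$ whose leading coefficient is an $\ell$-th power, so that $C_{F_2}$ has a rational point. By weak approximation, require:

- factorization types $(d)$, $(1,d-1)$ and $(2,1,\dots,1)$ at three primes split in $K_1(\mu_\ell)$;
- exactly one double root, and no other multiple root, modulo a further odd prime.

A cycle supported on $M^\flat_{N_0}\times\mathbb A^1$ completes $F_2$ to a closed point $q_2\in\mathcal Q$ with residue field $K_1$.

Take a smooth connected curve in $\mathcal Q$ through $q_1$ and $q_2$. Apply Lemma 5.2, approximating $q_2$ at those four primes and, for odd $\ell$, at a prime inert in $K_1(\mu_\ell)$. We obtain an $\ell'$-extension $k/K_0$ and $F\in\mathcal H(k)$ satisfying the hypotheses of Theorem 4.1, such that $M_F$ has an $n$-balanced $\ell'$-cycle.

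By the choice of $n$, it has a balanced one. Proposition 3.1 and Theorem 4.1 give, over an $\ell'$-extension, a twist for which $M_F^\chi$ and $C_F^\chi$ both have $\ell'$-cycles. Evaluation $M_F\times C_F\to V$ is $G$-invariant, so it induces a morphism
$$M_F^\chi\times C_F^\chi\to V.$$
Hence $V_{K_0}$ has an $\ell'$-cycle. ∎

## 7. Proof of the main results

**Proof of Theorem A.** For $v\in S$, let $\mathcal B_v\subset\operatorname{Br}X_{k_v}$ be the finite group of classes vanishing on $z_v$. It suffices to find, for each $\ell$, an $\ell'$-cycle on $X$ killed by all the $\mathcal B_v$.

*Reduction to adelic points* (following Liang [Li]). Choose a finite group $\mathcal B\subset\operatorname{Br}X$ surjecting onto $\operatorname{Br}X/\operatorname{Br}k$. Let $m$ be a multiple of $\ell$ that kills $\mathcal B$, $\operatorname{Br}\bar X$ and the $\mathcal B_v$. For $v$ in a sufficiently large finite set containing $S$, replace $z_v$ by an effective cycle congruent to it modulo $m$. We may take these cycles of a common degree $j\equiv1\pmod m$.

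Choose $k'/k$ of degree $j$ whose completions at these places are the residue fields of the cycles, counted with multiplicity. Take it linearly disjoint from a Galois extension splitting $\operatorname{Pic}\bar X$ and $\operatorname{Br}\bar X$. The cycles extend to an adelic point $(x_w)$ of $X_{k'}$ orthogonal to $\mathcal B$.

Passing to $k'$ changes neither $H^1(-,\operatorname{Pic}\bar X)$ nor the invariants of $\operatorname{Br}\bar X$. Since $j\equiv1\pmod m$, corestriction shows that $\mathcal B$ generates $\operatorname{Br}X_{k'}$ modulo constants. So $(x_w)$ lies in the Brauer–Manin set.

*Removing the Brauer group.* Choose classes $\beta_i\in\operatorname{Br}X_E$ generating $\operatorname{Br}\bar X$, for a finite extension $E/k'$. The point $(x_w)$ is orthogonal to their corestrictions. After subtracting constants, we may therefore assume that they vanish on it at every place of $E$.

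Take Severi–Brauer schemes for the $\beta_i$, and let $X_1\to X_{k'}$ be the fibre product of their Weil restrictions along $X_E\to X_{k'}$. By the Leray spectral sequence, $\operatorname{Br}X_{k'}\to\operatorname{Br}X_1$ is onto and $\operatorname{Br}\bar X_1=0$. The point $(x_w)$ lifts to the Brauer–Manin set of $X_1$, and hence to a universal torsor over $X_1$ [CS].

Let $V\to X_1$ be a smooth projective compactification of that torsor. It is rationally connected and locally soluble. Moreover $\operatorname{Br}\bar V=0$, and $\operatorname{Pic}\bar V$ is the permutation module on the boundary divisors. So $V$ has only constant Brauer classes over every field. The image on $X$ of any zero-cycle on $V$ is therefore killed by the $\mathcal B_v$. It remains to find an $\ell'$-cycle on $V$.

*Descent.* Replace $V$ by $(\operatorname{Res}_{k'/\mathbb Q}V\times\mathbb P^3)_{k_0}$. This variety has the same properties, and an $\ell'$-cycle on it gives one on the original. It has a universal torsor $\mathcal T$, under a quasi-trivial torus.

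The space $V(\mathbb C)$ is simply connected. Its $H_2$ is torsion-free because $\operatorname{Br}\bar V=0$, and its $H^2$ is $\operatorname{Pic}\bar V$. The homotopy sequence gives $\pi_1(\mathcal T)=\pi_2(\mathcal T)=0$. So Proposition 6.1 applies and provides a finite set of places.

By Moret-Bailly's theorem [MB], $V$ has a point over a Galois extension of $k_0$ totally split at these places and at infinity. Descend from this field to the fixed field of a Sylow $\ell$-subgroup through cyclic extensions of degree $\ell$, applying Proposition 6.1 at each step. The last field has degree prime to $\ell$ over $k_0$. So $V$ has an $\ell'$-cycle. ∎

**Proof of Corollary B.** Fano varieties are rationally connected, and smooth complete intersections of dimension at least 3 have only constant Brauer classes. This gives (1).

An intersection of two quadrics with a zero-cycle of odd degree has a rational point, by the Amer–Brumer theorem [Br]. Together with [AS], this gives (2), and (3) for intersections of two quadrics.

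For cubics of dimension at least 3, argue by induction with a Lefschetz pencil. Its fibres are geometrically integral and its generic fibre is rationally connected. By Harari's fibration theorem [Ha], sufficiency of the Brauer–Manin obstruction passes from the smooth fibres to the total space. The total space has only constant Brauer classes, so it satisfies the Hasse principle. ∎
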